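\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\hk}{\widehat{\mathbf{k}}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bmm}{\mathbf{m}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\hu}{\widehat{\mathbf{u}}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bal}{\boldsymbol{\alpha}}
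\newcommand{\bla}{\boldsymbol{\lambda}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\oK}{\overline{K}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\trdeg}{tr.deg}

\begin{document}

\title[Schanuel's conjecture for Anderson $t$-modules]{On Schanuel's conjecture for Anderson $t$-modules of arbitrary dimension}
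\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G09, 11J93}
\keywords{$t$-modules, logarithms, algebraic independence, Schanuel's conjecture}

\begin{abstract}
We prove a sharp Schanuel inequality, at every place of the rational function field, for any product of abelian Anderson $t$-modules each of which is simple or pure. The $t$-modules need not be uniformizable, and their coefficients may be transcendental. The lower bound is the dimension of the Zariski closure of a Frobenius-twisted orbit. For logarithms of algebraic points it is the exact transcendence degree of the full set of coordinates (over the field of periods, for uniformizable modules at infinity). For the two families studied by Gezmi\c{s} and Namoijam, we extend their theorem from tractable coordinates to all coordinates, apart from one explicit exception, and from algebraic points to arbitrary points.
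\end{abstract}

\maketitle

\section{Introduction}

Fix a power $q$ of a prime $p$, and put $K:=\FF_q(\theta)$ and $\bA:=\FF_q[t]$ for independent variables $\theta$ and $t$. Given a place $v$ of $K$, we write $\CC_v$ for the completed algebraic closure of $K_v$ and $\oK$ for the algebraic closure of $K$ inside it. The letter $L$ denotes a field between $K$ and $\CC_v$, and $\tau$ denotes the $q$-th power map. To adjoin a vector to a field means to adjoin its coordinates.

Following Anderson \cite{And86}, \textit{a $t$-module of dimension $d$ over $L$} is a pair $G=(\GG_a^d,\varphi)$, where $\varphi:\bA\to\Mat_d(L[\tau])$ is an $\FF_q$-algebra homomorphism such that the constant term $\rd\varphi(t)$ has $\theta$ as its only eigenvalue. We write $\End(G)$ for its endomorphism ring over $\CC_v$. Its \textit{exponential} is the unique series $\Exp_G=\sum_{i\geq0}C_i\tau^i$ with $C_0=\Id_d$ and $\Exp_G\,\rd\varphi(t)=\varphi(t)\Exp_G$. If $v=\infty$, it converges on all of $\Lie(G)(\CC_v)=\CC_v^d$. Its kernel $\Lambda_G$ is then the lattice of \textit{periods}, and $G$ is \textit{uniformizable} if $\Exp_G$ is surjective. If $v$ is finite, the series converges near the origin, and \emph{its arguments are always taken in a sufficiently small ball, depending only on $G$ and $v$}.

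The linear relations among logarithms of algebraic points are governed by Yu's sub-$t$-module theorem \cite{Yu97}. Algebraic independence was established by Papanikolas \cite{P08} for the Carlitz module, by Chang and Yu \cite{CY07} for Carlitz polylogarithms, and by Chang and Papanikolas \cite{CP12} for Drinfeld modules; Namoijam \cite{Nam25} added hyperderivatives. Gezmi\c{s} and Namoijam \cite{GN24} considered the tensor products $G_n$ and $\cE_n$ of the $n$-th Carlitz tensor power with a Drinfeld module of rank $r$ over $\oK$ and with its $(r-1)$-st exterior power. These have dimensions $rn+1$ and $rn+r-1$. They showed that $m$ logarithms of algebraic points which are linearly independent over the endomorphism ring give $rm$ algebraically independent quasi-logarithms. For $n\geq1$ these amount to the last $r$ coordinates of each logarithm, called \textit{tractable}. The remaining coordinates have been studied for periods, by Maurischat \cite{Mau18} for Carlitz tensor powers and by Maurischat and Namoijam \cite{MN26} under an open image hypothesis. The latter paper leaves the case of logarithms open.

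Our goal is to treat all coordinates of arbitrary vectors $\by$, for a general class of $t$-modules and at every place. The model is Schanuel's conjecture. Its analogue in dimension one goes back to Denis \cite{Den95} (see also \cite{BP20}, Thiery's Lindemann--Weierstrass theorem \cite{Thi95}, and the functional results of \cite{BNS26}). In higher dimension one might expect that $\trdeg_KL(\by,\Exp_G(\by))\geq\dim G$ whenever the $\bA$-orbit of $\Exp_G(\by)$ is Zariski dense. This is false. Let $\mathbf{C}$ be the Carlitz module, given by $t\mapsto\theta+\tau$, and let $E$ be the Drinfeld module of rank $p$ whose coefficients are the $p$-th roots of those of $(\theta+\tau)^p$. Then $\Exp_E(z)^p=\Exp_{\mathbf C}(z^p)$, although $E$ and $\mathbf{C}$ are not isogenous. We show that a Frobenius twist of the $\bA$-action accounts for this phenomenon exactly.

The \textit{weight} of an abelian $t$-module is its dimension divided by its rank. We call the $t$-module \textit{isobaric} if all its simple constituents have the same weight (see \S\ref{SS:weights}). Every simple abelian $t$-module is isobaric, and so is every pure one. Let
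\[
G=E_1\times\dots\times E_k,
\]
where $E_i=(\GG_a^{d_i},\varphi_i)$ is isobaric of weight $w_i$; repetitions are allowed. Choose powers $Q_i\geq d_i$ of $p$ such that the rational numbers $w_i/Q_i$ all have the same $p$-adic valuation. For $\bal=(\bal_1,\dots,\bal_k)\in G(\CC_v)$ we define
\begin{equation}\label{E:mu}
\mu(\bal):=\dim\overline{\bigl\{\bigl(\varphi_1(a^{Q_1})\bal_1,\dots,\varphi_k(a^{Q_k})\bal_k\bigr)\ \big|\ a\in\bA\bigr\}},
\end{equation}
where the bar denotes Zariski closure. This number does not depend on the choice of the $Q_i$ (see \S\ref{S:main}). Our main result is the following.

\begin{theorem}\label{T:1}
Let $v$ be any place of $K$, and let $G$ be a product of isobaric $t$-modules defined over a field $L\subseteq\CC_v$. Let $\by\in\Lie(G)(\CC_v)$ and $\bal:=\Exp_G(\by)$. Then
\[
\trdeg_KL(\by,\bal)\geq\mu(\bal).
\]
If $G$ and $\bal$ are defined over $\oK$, then the following assertions also hold:
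\begin{itemize}
\item[(i)] If $v$ is finite, then $\trdeg_{\oK}\oK(\by)=\mu(\bal)$.
\item[(ii)] If $v=\infty$ and $G$ is uniformizable, then $\trdeg_{\oK(\Lambda_G)}\oK(\Lambda_G,\by)=\mu(\bal)$.
\end{itemize}
\end{theorem}

The theorem does not extend to all abelian $t$-modules: the inequality fails for an extension of the Carlitz module by its tensor square (Example~\ref{Ex:mixed}). For powers of a simple $t$-module it takes a familiar form.

\begin{corollary}\label{C:1}
Let $E=(\GG_a^d,\varphi)$ be a simple abelian $t$-module over $L\subseteq\CC_v$ such that $\rd\varphi(t)$ has a Jordan block of size prime to $p$. If the points $\bal_\ell=\Exp_E(\by_\ell)$, $1\leq\ell\leq m$, are linearly independent over $\End(E)$, then
\[
\trdeg_KL(\by_1,\dots,\by_m,\bal_1,\dots,\bal_m)\geq dm.
\]
In particular, suppose that $L=\oK$. If the $\bal_\ell$ are algebraic, then all $dm$ coordinates of the $\by_\ell$ are algebraically independent over $\oK$. If the $\by_\ell$ are algebraic, the same holds for the coordinates of the $\bal_\ell$.
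\end{corollary}

For the families $G_n$ and $\cE_n$ we can allow periods among the $\by_\ell$, so that the independence hypothesis is exactly that of \cite{GN24}.

\begin{theorem}\label{T:2}
Let $\phi$ be a Drinfeld module of rank $r\geq2$ over $L\subseteq\CC_\infty$. Let $G$ be the associated $t$-module $G_n$ with $n\geq1$ or $\cE_n$ with $n\geq0$, let $d:=\dim G$, and let $K_G$ be the fraction field of $\End(G)$. Suppose that $\by_1,\dots,\by_m\in\Lie(G)(\CC_\infty)$ are linearly independent over $K_G$, and put $L_1:=L(\Exp_G(\by_1),\dots,\Exp_G(\by_m))$.
\begin{itemize}
\item[(i)] Let $F_1,\dots,F_r$ be the quasi-periodic functions attached to a basis of the de Rham module of $G$ defined over $\overline{L}$. Then
\[
\trdeg_KL_1\bigl(F_i(\by_\ell)\mid 1\leq i\leq r,\ 1\leq\ell\leq m\bigr)\geq rm.
\]
For $n\geq1$, the $F_i(\by_\ell)$ may be replaced by the tractable coordinates of the $\by_\ell$.
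\item[(ii)] We have $\trdeg_KL_1(\by_1,\dots,\by_m)\geq dm$, except possibly when $p$ divides $d$ and the $K_G$-span of the $\by_\ell$ contains all of $\Lambda_G$.
\end{itemize}
\end{theorem}

\begin{remark}
The case $L_1\subseteq\oK$ of (i) is the main result of \cite{GN24}. In that case (ii) raises the number of algebraically independent coordinates of each logarithm from $r$ to $rn+1$, respectively $rn+r-1$, for $n\geq1$. The exception in (ii) does occur; see Remark~\ref{R:exception}.
\end{remark}

We now describe the strategy, which has a functional part and an arithmetic part. In the functional part we determine the relations among Anderson generating functions. The usual method \cite{P08,CP12,Har11} relies on scalar matrices in a motivic Galois group, and as used there it requires a rigid analytic trivialization. We work instead with the affine symmetries of the variety of relations and with a formal solution at $t=\infty$. Averaging the Dieudonn\'e--Manin cocharacter shows that this variety is a weighted cone. After the twist \eqref{E:mu}, its vertices form an affine subspace.

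In the arithmetic part we pass from functions to values over a field of positive transcendence degree, where the results of \cite{ABP04,P08} do not apply. A relation among the values produces zeros at the points $\theta^{1/q^j}$, and inseparability forces these zeros to have high multiplicity. We exclude this with an auxiliary function of the kind introduced by Anderson, Brownawell, and Papanikolas \cite{ABP04}. To obtain a Liouville inequality we first move the parameters slightly, by a gap argument in the spirit of criteria for algebraic independence such as \cite{Phi86}. For the periods in Theorem~\ref{T:2} we use Pink's theorem \cite{Pink97}, following \cite{CP12,Nam25,MN26}.

The paper is organized as follows. Preliminaries are collected in \S\ref{S:prelim}. The functional part is carried out in \S\ref{S:functional}, and the arithmetic part in \S\ref{S:spec}. We prove Theorem~\ref{T:1} and Corollary~\ref{C:1} in \S\ref{S:main}, and Theorem~\ref{T:2} in \S\ref{S:families}.

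\section{\texorpdfstring{$t$}{t}-modules and difference modules}\label{S:prelim}

In this section we recall the objects attached to an abelian $t$-module and record some elementary facts about them. We put $\bk:=\CC_v(t)$ and $\hk:=\CC_v((1/t))$. For a series $f=\sum c_it^i$ we write $f^{(j)}:=\sum c_i^{q^j}t^i$, and we twist matrices entry by entry. An operator $B=\sum B_j\tau^j$ acts on vectors of series by $B\cdot\mathbf{x}:=\sum B_j\mathbf{x}^{(j)}$.

\subsection{\texorpdfstring{$t$}{t}-motives and weights}\label{SS:weights}
The \textit{$t$-motive} of $G$ is $\cM:=\Mat_{1\times d}(\CC_v[\tau])$, on which $t$ acts by right multiplication by $\varphi(t)$. We always assume that $G$ is \textit{abelian}, meaning that $\cM$ is free of some finite rank $r$ over $\CC_v[t]$. For a basis $\bmm=[m_1,\dots,m_r]^{\tr}$ we write $\tau\bmm=\Theta\bmm$ and $\Theta_j:=\Theta^{(j-1)}\cdots\Theta^{(1)}\Theta$. The nonconstant elementary divisors of $\Theta$ are the powers of $t-\theta$ whose exponents are the sizes of the Jordan blocks of $\rd\varphi(t)$. In particular, $\det\Theta$ is a constant multiple of $(t-\theta)^d$. If $G$ is defined over an algebraically closed field $L$, we choose $\bmm$ over $L$.

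A \textit{difference module} is a finite dimensional $\bk$-vector space with a bijection $\tau$ which is semilinear for twisting. Its \textit{weight} is the degree in $t$ of the determinant of a matrix of $\tau$, divided by the dimension. We say that $G$ is \textit{simple} if the difference module $M:=\bk\otimes_{\CC_v[t]}\cM$ is simple, and \textit{isobaric} if all nonzero subquotients of $M$ have the same weight. This weight is then $d/r$.

For two abelian $t$-modules we have
\begin{equation}\label{E:hom}
\Hom(G,G')\otimes_{\bA}\FF_q(t)=\Hom(M',M).
\end{equation}
Indeed, morphisms of $t$-modules correspond to morphisms of $t$-motives. The polar divisor of the matrix of a morphism $M'\to M$ agrees with its own twist away from $\theta$. As it has finite support, it is defined over $\FF_q$, so the matrix has a denominator in $\bA$.

\begin{lemma}\label{L:slopes}
There are an integer $f\geq1$, a basis $e_1,\dots,e_r$ of $\hk^r$, and positive integers $n_1,\dots,n_r$ such that $\Theta_f^{-1}e_j^{(f)}=t^{-n_j}e_j$. Moreover, $\Theta_{kf}^{-1}$ is regular at $t=\infty$ for all large $k$.
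\end{lemma}

\begin{proof}
Apart from the sign of the $n_j$, the first assertion is the Dieudonn\'e--Manin classification \cite[Thm.~2.4.5]{Lau96}. The $\CC_v[t]$-linear map $\iota:\cM\to\hk$ with $\iota(\bmm)=e_j$ satisfies $\iota(\tau^fm)=t^{n_j}\iota(m)^{(f)}$. Since $\cM$ is finitely generated over $\CC_v[\tau^f]$, the inequality $n_j\leq0$ would bound the degrees in $\iota(\cM)$ from above. This is impossible for a nonzero $\CC_v[t]$-module. Finally, if $P$ has columns $e_j$, then $\Theta_{kf}^{-1}=P\diag(t^{-kn_j})(P^{-1})^{(kf)}$.
\end{proof}

For nonconstant $T\in\bA$, let $G_T$ be the $t$-module $t\mapsto\varphi(T)$, with $T(\theta)$ in the role of $\theta$. It is abelian and has the same exponential as $G$. Its difference module is $M$, regarded over $\CC_v(T)$.

\begin{lemma}\label{L:restrict}
If $G$ is simple, then the difference module of $G_T$ is a direct sum of isomorphic simple modules. If $G$ is isobaric of weight $w$, then $G_T$ is isobaric of weight $w/\deg T$.
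\end{lemma}

\begin{proof}
Regard a simple difference module over $\CC_v(T)$. Multiplication by $t$ is an endomorphism, so it preserves each isotypic component of the socle. Such a component is therefore the whole module. For the second assertion, apply this to the constituents of $M$. Restriction of scalars preserves the degree of the determinant and multiplies the dimension by $\deg T$.
\end{proof}

\subsection{Orbits and endomorphisms}\label{SS:orbits}
For $\bal\in G(\CC_v)$, let $H_{\bal}$ be the identity component of the Zariski closure of $\varphi(\bA)\bal$. It contains $\varphi(a)\bal$ for some nonzero $a\in\bA$. Let $\cM'\subseteq\cM$ consist of the forms vanishing on $H_{\bal}$. Since $H_{\bal}$ is connected, $\cM/\cM'$ has no $\CC_v[\tau]$-torsion. Its $\CC_v[t]$-torsion is finite dimensional and $\tau$-stable, hence zero. Thus $H_{\bal}$ is an abelian $t$-module with $t$-motive $\cM/\cM'$. We may therefore choose a basis $\bmm=(\bmm',\bmm'')$ of $\cM$ in which $\bmm'$ is a basis of $\cM'$. We call such a basis \textit{adapted to $\bal$}.

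\begin{lemma}\label{L:orbits}
The following assertions hold.
\begin{itemize}
\item[(i)] If $\rd\varphi(t)=\theta\Id_d$, then $H_{\bal}$ is the same for $G$ and for $G_T$.
\item[(ii)] If $M$ is semisimple and $\bal_1,\dots,\bal_m$ are linearly independent over $\End(G)$, then $H_{(\bal_1,\dots,\bal_m)}=G^m$.
\item[(iii)] If $G$ is simple and $\rd\varphi(t)$ has a Jordan block of size prime to $p$, then $\End(G_{t^Q})=\End(G)$ for every power $Q$ of $p$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $H\subseteq H_{\bal}$ be the subgroup obtained from $G_T$. Its germ at the origin is $\Exp_G(\Lie(H))$, which is stable under $\varphi(t)$. So $H$ is stable under $\varphi(t)$, and it contains a subgroup $\varphi(a\bA)\bal$ of finite index in $\varphi(\bA)\bal$.

(ii) Otherwise the submodule $\cM'\subseteq\cM^m$ is nonzero, and semisimplicity gives a nonzero morphism $M\to\bk\otimes\cM'$. By \eqref{E:hom}, a multiple of it is a nonzero morphism $G^m\to G$ vanishing on $H_{(\bal_1,\dots,\bal_m)}$. A further multiple vanishes at $(\bal_1,\dots,\bal_m)$, a contradiction.

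(iii) The operator $e\mapsto[e,\varphi(t)]$ on $\End(G_{t^Q})$ has vanishing $Q$-th power. If it is not zero, there is an $e$ for which $c:=[e,\varphi(t)]$ is a nonzero element of $\End(G)$. By simplicity and \eqref{E:hom}, $\rd c$ is invertible. Then $\nabla:=(\rd c)^{-1}\rd e$ and $\mathsf{n}:=\rd\varphi(t)-\theta\Id_d$ satisfy $[\nabla,\mathsf{n}]=\Id_d$. If $x$ generates a Jordan block of size $j$, we obtain $0=\nabla\mathsf{n}^jx=j\mathsf{n}^{j-1}x+\mathsf{n}^j\nabla x$. Projecting to that block shows that $p$ divides $j$, contrary to the hypothesis.
\end{proof}

\subsection{Anderson generating functions}\label{SS:AGF}
Suppose that $|\theta|\neq1$. Let $\mathbb{D}\subset\mathbb{P}^1$ be the disc $|t|\leq|\theta|$ if $|\theta|>1$, and the disc $|t|\geq|\theta|$ if $|\theta|<1$. For $\by\in\Lie(G)(\CC_v)$ and $\bal:=\Exp_G(\by)$, put
\[
\cG_{\by}:=\sum_{i\geq0}C_i\bigl((\rd\varphi(t)-t\Id_d)^{-1}\by\bigr)^{(i)},\qquad
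\widehat{\cG}_{\bal}:=-\sum_{i\geq0}\bigl(\varphi(t^i)\bal\bigr)t^{-i-1}\in\hk^d.
\]
The terms of $\cG_{\by}$ with $i\geq1$ are holomorphic on $\mathbb{D}$, and their sum converges uniformly there. For $|\theta|>1$ this holds because $\Exp_G$ is entire, and $\cG_{\by}$ is the usual Anderson generating function \cite[\S4.2]{NP21}. For $|\theta|<1$ it holds because $\by$ is small and $|C_i|\leq c^{q^i-1}$ for some $c$. This bound follows by induction from the functional equation for $t^Q$, where $Q\geq d$ is a power of $p$. In this second case $\widehat{\cG}_{\bal}$ is the expansion of $\cG_{\by}$ at $t=\infty$.

Both vectors satisfy $\varphi(t)\cdot\cG=t\cG+\bal$. Hence $(tm)\cdot\cG=t(m\cdot\cG)+m(\bal)$ for $m\in\cM$. It follows that $\bu=\bu_{\by}:=\bmm\cdot\cG_{\by}$ and $\hu:=\bmm\cdot\widehat{\cG}_{\bal}$ satisfy the same equation
\begin{equation}\label{E:diff}
\bu^{(1)}=\Theta\bu+\bb,\qquad\hu^{(1)}=\Theta\hu+\bb.
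\end{equation}
Here $\bb\in L[t]^r$ if $G$, $\bmm$, and $\bal$ are defined over $L$. The vector $\bg=\bg_{\by}:=\bu^{(1)}$ is holomorphic on $\mathbb{D}$, apart from a possible pole at $t=\infty$. For an adapted basis we write $\bu=(\bu',\bu'')$, and similarly for $\hu$ and $\bg$.

\begin{lemma}\label{L:linear}
For an adapted basis, no $\bk$-linear relation among $1$ and the entries of $\hu$ involves $\hu''$.
\end{lemma}

\begin{proof}
Suppose that $m\in\cM$ and $m\cdot\widehat{\cG}_{\bal}\in\bk$. Then $(hm)\cdot\widehat{\cG}_{\bal}$ is a polynomial for some nonzero $h\in\CC_v[t]$. It involves only negative powers of $t$, so it is zero. Thus $hm$ vanishes on $\varphi(\bA)\bal$. Therefore $hm\in\cM'$, and so $m\in\cM'$.
\end{proof}

\section{Algebraic relations among Anderson generating functions}\label{S:functional}

Throughout this section $|\theta|\neq1$ and $G=E_1\times\dots\times E_k$, where $E_i$ is isobaric of weight $w_i$. Our aim is the following theorem.

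\begin{theorem}\label{T:functional}
Suppose that $w_1,\dots,w_k$ have the same $p$-adic valuation. Then, for a basis adapted to $\bal$, the entries of $\bu''$ are algebraically independent over $\bk(\bu')$.
\end{theorem}

Let $\Omega$ be an algebraic closure of $\hk$. Let $I\subset\bk[X_1,\dots,X_r]$ be the ideal of relations of $\bu$, and let $V\subseteq\Omega^r$ be its zero set. The space $\Omega^r=\Hom_{\bk}(M,\Omega)$ is the direct sum of subspaces $B_i$, defined over $\bk$, which correspond to the difference modules $M_i$ of the factors $E_i$.

\begin{proposition}\label{P:cone}
For some positive integer $c$ with all $cw_i$ integral, the set $V-\hu$ is stable under the linear action $\eta$ of $\GG_m$ in which $\eta(z)$ acts on $B_i$ by $z^{cw_i}$.
\end{proposition}

\begin{proof}
Let $\fG$ be the group generated by the bijections $x\mapsto\Theta^{-1}(\gamma x-\bb)$ of $\Omega^r$, where $\gamma$ runs through the automorphisms of $\Omega$ extending the twist on $\bk$. It contains $\Aut(\Omega/\bk)$. By \eqref{E:diff}, the automorphism $P\mapsto P^{(1)}(\Theta X+\bb)$ maps $I$ onto itself, so $\fG$ preserves $V$. We call a linear subspace \textit{stable} if it is preserved by the semilinear parts of the elements of $\fG$. Each $B_i$ is stable.

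With the notation of Lemma~\ref{L:slopes}, define a linear action $\nu$ of $\GG_m$ by $\nu(z)e_j:=z^{n_j}e_j$. Let $Z$ be either $V-\hu$ or a stable subspace. We claim that $\nu$ preserves $Z$. By \eqref{E:diff}, $Z$ is preserved by $x\mapsto\Theta^{-1}\gamma x$ whenever $\gamma$ extends the twist on $\hk$. So $Z$ is the zero set of its ideal over $\hk$, and in the coordinates given by the $e_j$ this ideal is preserved by
\[
P\longmapsto P^{(f)}(t^{n_1}X_1,\dots,t^{n_r}X_r).
\]
Consider the part of the ideal of bounded degree, and its reduced echelon basis with respect to the monomials. The operator above sends each basis element to a multiple of itself. Twisting does not change degrees in $t$, so all monomials occurring in a basis element have the same $\nu$-weight. This proves the claim.

Next we show that, for every stable subspace $B\subseteq B_i$,
\begin{equation}\label{E:det}
\det\bigl(\nu(z)|_B\bigr)=z^{fw_i\dim B}.
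\end{equation}
The subspace $B$ is defined over $\bk^{1/Q}=\CC_v(t^{1/Q})$ for some power $Q$ of $p$, and it is dual to a quotient $M_B$ of $\bk^{1/Q}\otimes M_i$. Regarded over $\bk$, the module $M_B$ is a quotient of $M_i^{\oplus Q}$, so it has weight $w_i$. Restriction of scalars replaces the determinant of $\tau$ by its $Q$-th power. Hence the determinant of $\tau$ on $M_B$ over $\bk^{1/Q}$ has degree $w_i\dim B$ in $t$. On the other hand, $B$ projects isomorphically onto the span of some of the $e_j$. This projection commutes with $\nu$ and with $x\mapsto\Theta_f^{-1}x^{(f)}$. So the corresponding $n_j$ add up to $fw_i\dim B$, which is \eqref{E:det}.

Choose in each $B_i$ a maximal chain of stable subspaces, and let $S$ run through the successive quotients. Let $\Gamma$ be the identity component of the group of affine transformations of $\Omega^r$ which preserve $V$ and whose linear parts preserve the $B_i$ and these chains. It is normalized by $\fG$, and it contains the action $\nu$ centered at $\hu$. Let $\overline{\Gamma}$ be its image in $\prod_S\GL(S)$. The fixed space in $S$ of the unipotent radical of $\overline{\Gamma}$ is nonzero and stable, so it equals $S$. Therefore $\overline{\Gamma}$ is reductive.

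The connected center $\overline{Z}$ of $\overline{\Gamma}$ is thus a torus, which maps by an isogeny onto the abelianization. By \eqref{E:det}, it has a cocharacter $\chi$ whose average weight on each quotient $S$ of $B_i$ is $c_1w_i$, where $c_1>0$ is independent of $S$ and $i$. The $\fG$-conjugates of $\chi$ are cocharacters of $\overline{Z}$ with the same weights on each $S$, so they are finite in number. Their product $\chi'$ is $\fG$-invariant, and its weight spaces in $S$ are therefore stable. Hence $\chi'$ has a single weight $c_2w_i$ on $S$, where $c_2>0$ is again independent of $S$ and $i$.

Finally, take a maximal torus of $\Gamma$ containing the action $\nu$ centered at $\hu$. As all $n_j$ are positive, $\hu$ is the only fixed point of this action, so the whole torus fixes $\hu$. Its image is a maximal torus of $\overline{\Gamma}$ and so contains $\overline{Z}$. Thus a positive power of $\chi'$ lifts to a cocharacter of $\Gamma$ fixing $\hu$. The linear part of the lift is diagonalizable and has the single weight $cw_i$ on $B_i$, for some $c>0$. After passing to a further power we may take $c$ integral.
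\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:functional}]
The set $W:=\{x\in\Omega^r\mid V+x=V\}$ is a closed subgroup of $\Omega^r$, and it is $\eta$-stable by Proposition~\ref{P:cone}. It is therefore the zero set of $\eta$-homogeneous additive polynomials. The $p^a$-th power of a coordinate on $B_i$ has weight $cw_ip^a$, and by hypothesis this weight determines $a$. Hence every homogeneous additive polynomial is a power of a linear form, and $W$ is a linear subspace.

Let $Y$ be the set of all $x$ such that $V-x$ is $\eta$-stable. We have $\hu+x\in Y$ if and only if $x-\eta(z)x\in W$ for all $z$. Since the weights of $\eta$ are positive, this is equivalent to $x\in W$. Thus $Y=\hu+W$ is an affine subspace. By its definition $Y$ is preserved by $\Aut(\Omega/\bk)$, so it is cut out by affine-linear equations over the perfect closure of $\bk$. That field is linearly disjoint from $\hk$ over $\bk$, and the equations hold at $\hu$. By Lemma~\ref{L:linear}, they do not involve the coordinates $X''$ corresponding to $\bmm''$.

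Consequently $V$ is invariant under all translations in the coordinates $X''$. If $P\in I$ is written as a polynomial in $X''$, all its coefficients therefore vanish on $V$, and so they belong to $I$.
\end{proof}

\section{Specialization of solutions of difference equations}\label{S:spec}

In this section $v=\infty$ and $|\theta|=q$, and the notation is independent of that of the other sections. For $f=\sum f_it^i$ with coefficients in a complete valued field or in a Banach algebra, we put $\|f\|:=\sup|f_i|$ and $\|f\|_\theta:=\sup|f_i|q^i$. We write $\TT_\theta$ for the ring of series with $|f_i|q^i\to0$. Twisting raises the $f_i$ to the $q$-th power, so $\|f^{(1)}\|_\theta\leq\|f\|_\theta^q$.

We need the following substitute for the specialization theorem of Papanikolas \cite[Thm.~5.2.2]{P08}, in which $L$ is algebraic over $K$.

\begin{theorem}\label{T:spec}
Let $K\subseteq L\subseteq\CC_\infty$ and $\Phi\in\GL_r(L(t))$. Assume that the poles of $\Phi$ in $\CC_\infty$ belong to $\oK$ and have absolute value greater than $q$, and that $\det\Phi$ has no zero in $\CC_\infty^\times$. If $\psi\in\TT_\theta^r$ satisfies $\psi=\Phi\psi^{(1)}$, then
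\[
\trdeg_KL(\psi(\theta))\geq\trdeg_{L(t)}L(t,\psi).
\]
\end{theorem}

Shrinking $L$ only strengthens the assertion, so we assume that $L$ is finitely generated over $K$. Put
\[
e:=\trdeg_KL,\qquad\delta:=\trdeg_LL(\psi(\theta)),\qquad g:=\trdeg_{L(t)}L(t,\psi).
\]
We must show that $g\leq e+\delta$. Let $D$ be the least common denominator of $\Phi$, normalized by $D(0)=1$. Then $\omega:=\prod_{j\geq0}D^{(j)}$ is a unit of $\TT_\theta$. We replace $\psi$ by $\omega\cdot(1,\psi)$, $\Phi$ by $D\diag(1,\Phi)$, and $r$ by $r+1$. From now on, therefore:
\begin{itemize}
\item $\Phi\in\Mat_r(L[t])$ has degree at most $\Delta$, where $\Delta\geq1$;
\item $\det\Phi$ is a nonzero constant times a polynomial in $\oK[t]$ having no zero in the region $1<|t|\leq q$;
\item $\delta$ and $g$ are the transcendence degrees of the ratios of the entries of $\psi(\theta)$ and of $\psi$.
\end{itemize}

\subsection{Analytic families of solutions}\label{SS:family}
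Let $x$ be a finite tuple in $\CC_\infty$ which includes the coefficients of $\Phi$. For any tuple $x'$ of the same length, $\Phi_{x'}$ denotes the matrix obtained by replacing $x$ by $x'$. Choose $\psi_0\in\oK[t]^r$ close to $\psi$, a small $\pi\in K^\times$, and a tuple $x^0$ in $\oK$ with $|x-x^0|\leq|\pi|$. Let $E\subseteq\CC_\infty$ be a complete field containing $K$ and these data. Let $\cA:=E\langle z\rangle$ be the Tate algebra of the polydisc with coordinates $\mathsf{x}=x^0+\pi z$.

Put $a:=\max(1,\|\Phi\|_\theta)$. On the ball $\|h\|_\theta\leq1/(qa)$, the additive map $h\mapsto\Phi_{\mathsf x}h^{(1)}$ multiplies norms by at most $1/q$. If our choices are close enough, this ball contains $\psi-\psi_0$ and $\Phi_{\mathsf x}\psi_0^{(1)}-\psi_0$. The contraction principle gives a unique solution of $\psi_{\mathsf x}=\Phi_{\mathsf x}\psi_{\mathsf x}^{(1)}$ with coefficients in $\cA$ such that $\psi_{\mathsf x}-\psi_0$ lies in the ball. It can be evaluated at any point $x'$ of the polydisc over any complete extension of $E$. By uniqueness $\psi_x=\psi$, and we have
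\begin{equation}\label{E:lip}
\|\psi_{x'}-\psi_{x''}\|_\theta=O(|x'-x''|).
\end{equation}

The vector $f=\sum f_it^i$ of monomials of degree $N$ in $\psi_{\mathsf x}$ satisfies $f=Sf^{(1)}$, where the symmetric power $S$ of $\Phi_{\mathsf x}$ has degree at most $N\Delta$. The numbers $s_i:=\max(1,\|S\|)\sup_{j\geq i}|f_j|$ tend to $0$ and satisfy $s_{i+N\Delta}\leq s_i^q$. So there is a $c>0$ such that
\begin{equation}\label{E:decay}
\log_q|f_i|\leq-c\,q^{i/(N\Delta)}\quad\text{for all large }i,
\end{equation}
uniformly on the polydisc (compare \cite[Prop.~3.1.3]{ABP04}).

\begin{lemma}\label{L:insep}
There is a constant $c_0$ such that, for every power $Q$ of $q$, the point $\xi:=\theta^{1/Q}$ has the following properties. We have $[L(\xi):L]\geq Q/c_0$, and every $F\in L[t,\psi]$ which vanishes at $\xi$ vanishes there to order at least $Q/c_0$.
\end{lemma}

\begin{proof}
Take $x$ with $L=K(x)$, and take $E$ finite over $K_\infty$. Let $\mathcal{B}\subset\CC_\infty$ be the image of $\cA$ under evaluation at $x$, and let $\mathcal{L}\supseteq L$ be its fraction field. By Noether normalization \cite[\S6.1.2]{BGR}, $\mathcal{B}$ is finite over a Tate algebra over $E$. The Gauss valuation of the latter is discrete, so $\mathcal{L}$ carries a $\mathbb{Z}$-valued valuation taking a nonzero value $-c_0$ at $\theta$. If $Q':=[\mathcal{L}(\xi):\mathcal{L}]$, then $\xi^{Q'}\in\mathcal{L}$, and therefore $Q'\geq Q/c_0$.

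After clearing denominators, $F$ is the value at $x$ of a series in $\TT_\theta$ with coefficients in $\cA$. Weierstrass division over $\cA$ gives $F\equiv R$ modulo $t^Q-\theta=(t-\xi)^Q$, for some $R\in\mathcal{B}[t]$. Since $R(\xi)=0$, the polynomial $R$ is divisible by the minimal polynomial $(t-\xi)^{Q'}$ of $\xi$ over $\mathcal{L}$.
\end{proof}

\subsection{A Liouville inequality at nearby points}
By a \textit{height} on a field we mean a function $h(y)=\sum_w\log^+|y|_w$, for a family of non-archimedean absolute values satisfying the product formula.

\begin{lemma}\label{L:approx}
For every $e$ there is an integer $B$ with the following property. Let $\bC\supseteq\CC_\infty$ be a complete algebraically closed field, let $\kappa\supseteq\FF_q$ be a trivially valued subfield, and let $k$ be the algebraic closure of $\kappa(\theta)$ in $\bC$. Let $x$ be a finite tuple in $\bC$ with $\trdeg_kk(x)\leq e$. Then for every large $H$ there are a number $U\in[H,H^B]$, a specialization $x'$ of $x$ over $k$ with entries in $\bC$, and a height $h$ on $L':=\kappa(\theta,x')$ such that:
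\begin{itemize}
\item[(a)] the entries of $x'$ have height at most $1$;
\item[(b)] $|x'-x|\leq q^{-10U}$;
\item[(c)] $q^{-U}\leq|y|\leq q^U$ for every nonzero $y\in L'$ with $h(y)\leq H$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $x_1,\dots,x_e$ is a separating transcendence basis of $k(x)/k$. By the implicit function theorem, every $(x'_1,\dots,x'_e)$ close to $(x_1,\dots,x_e)$ extends to a specialization $x'$ with $|x'-x|=O(\max_{i\leq e}|x'_i-x_i|)$.

For $0\leq j\leq e+1$ put $a_j:=(e+4)^{e+1-j}$ and $b_j:=(j+1)(a_0+1)$. Call a subset $I\subseteq\{1,\dots,e\}$ of cardinality $j$ \textit{free} if $\log_q|P(\theta,x_I)|\geq-H^{b_j}$ for every nonzero polynomial $P$ over $\kappa$ of total degree at most $H^{a_j}$. The empty set is free. Fix a maximal free set $I$, of cardinality $j$, and put $U:=2H^{b_j}$ and $D:=H^{a_{j+1}}$. Thus $B:=b_e+1$ will do.

For $i\in I$ let $x'_i:=x_i$. For every other $i\leq e$ there is a nonzero $P_i$ of degree at most $D$ with $\log_q|P_i(\theta,x_I,x_i)|<-H^{b_{j+1}}$. As $I$ is free, the leading coefficient of $P_i(\theta,x_I,Y)$ has absolute value at least $q^{-U/2}$. This polynomial therefore has a root $x'_i$ with
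\[
\log_q|x'_i-x_i|\leq-(H^{b_{j+1}}-H^{b_j})/D.
\]
Since $b_{j+1}-a_{j+1}\geq b_j+1$, the resulting specialization satisfies (b).

The field $L'$ has degree $O(D^e)$ over the rational function field $\kappa(\theta,x_I)$. Let $h_0$ be the absolute Weil height defined by the prime divisors of $\mathbb{P}^{j+1}_\kappa$. By Gauss's lemma, $h_0(y)$ is the largest degree of a coefficient of the primitive minimal polynomial of $y$ over $\kappa[\theta,x_I]$, divided by the degree of $y$. The entries of $x'$ satisfy $h_0=O(D)$, so $h:=h_0/(HD)$ satisfies (a). If $h(y)\leq H$, the coefficients of the minimal polynomial of $y$ have degree at most $H^3D^{e+1}\leq H^{a_j}$. Those that are nonzero thus have absolute value between $q^{-U/2}$ and $q^{U/2}$, which gives (c).
\end{proof}

\subsection{A zero estimate}
Let $\ell_N$ be the dimension of the $\overline{L}(t)$-span of the monomials of degree $N$ in $\psi$.

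\begin{proposition}\label{P:zero}
There is a constant $C$, depending only on $e$, $r$, and $\Delta$, with the following property. Let $N\geq1$, and let $\xi\in\oK$ satisfy $1<|\xi|\leq q$. Let $P_1,\dots,P_s\in L[t][X_1,\dots,X_r]$ be forms of degree $N$ in $X$ such that $\ord_\xi P_j(\psi)\geq CN$ for all $j$. Then the forms $P_j|_{t=\xi}$ span a subspace of codimension at least $\ell_N/2$ in the space of forms of degree $N$.
\end{proposition}

\begin{proof}
With $B$ as in Lemma~\ref{L:approx}, put
\[
C_1:=2\Delta(2B+1),\qquad C_2:=(1+3^r)C_1,\qquad C:=(e+1)C_2.
\]
We apply \S\ref{SS:family} with $E=\CC_\infty$ to the tuple $x$ formed by $\xi$ and the coefficients of $\Phi$ and of the $P_j$.

\smallskip
\textit{Step 1: an isolated point.}
For $0\leq i\leq e+1$, let $\fa_i\subset\cA$ be the ideal generated by the polynomials over $\oK$ vanishing at $x$, together with the first $iC_2N$ Taylor coefficients at $\xi$ of the series $P_{j,\mathsf x}(\psi_{\mathsf x})$. These ideals lie in the maximal ideal $\mathfrak{m}$ of $x$. Choose primes $\mathfrak{m}\supseteq\fp_{e+1}\supseteq\dots\supseteq\fp_0$ with $\fp_i$ minimal over $\fa_i$. Since $\dim\cA/\fa_0\leq e$, there is an $i\geq1$ with $\fp_i=\fp_{i-1}=:\fp$. Fix this $i$ and put $n:=iC_2N$.

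By Noether normalization, $\cA/\fp$ is finite over a Tate algebra $\CC_\infty\langle\zeta_1,\dots,\zeta_b\rangle$. The usual proof \cite[\S5.2.4, \S6.1.2]{BGR} uses only substitutions $z_j\mapsto z_j+z_l^c$, so we may take the $\zeta_j$ in $\FF_q[z]$. Let $\bC$ be a completed algebraic closure of the fraction field of $\CC_\infty\langle\zeta\rangle$ with its Gauss norm. The domain $\cA/\fp$ embeds in $\bC$. By finiteness the embedding is continuous, so it is evaluation at a point $x^*$ of the polydisc over $\bC$. The field $\kappa:=\FF_q(\zeta)\subset\bC$ is trivially valued. We record three facts.
\begin{itemize}
\item[(1)] Every $P_{j,x^*}(\psi_{x^*})$ vanishes to order at least $n$ at $\xi$.
\item[(2)] The monomials of degree $N$ in $\psi_{x^*}$ span a space of dimension at least $\ell_N$ over $\oK(x^*,t)$.
\item[(3)] If a specialization $x'$ of $x^*$ over $\overline{\kappa(\theta)}$ is close enough to $x^*$ and is a zero of $\fa_{i-1}$, then $x'=x^*$.
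\end{itemize}
Here (1) holds because $\fa_i\subseteq\fp$. For (2), the inclusions $\fa_0\subseteq\fp\subseteq\mathfrak{m}$ give an isomorphism $\oK[x^*]\cong\oK[x]$ which carries relations of $\psi_{x^*}$ to relations of $\psi$. For (3), some $F\notin\fp$ multiplies a power of $\fp$ into $\fa_{i-1}$. By continuity $F(x')\neq0$, so $x'$ is a zero of $\fp$. Moreover $\zeta(x')=\zeta(x^*)$, because $\zeta$ is a polynomial map and $\zeta(x^*)$ has entries in $\kappa$. Only finitely many zeros of $\fp$ have a given value of $\zeta$, and (3) follows.

\smallskip
\textit{Step 2: relations of small degree.}
Let $J$ be a large integer. Apply Lemma~\ref{L:approx} to $x^*$ with $H:=q^{2J}$, obtaining $U$, $x'$, $L'$, and $h$. Write $\Phi'$, $\psi'$, $P'_j$ for the values at $x'$ of the corresponding families. For large $J$ we have $\psi'\neq0$, and $\det\Phi'$ has the same zeros as $\det\Phi$. All implied constants below are independent of $J$.

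We call an element of $L'$ \textit{light} if its height is at most $J^{O(1)}$, and \textit{moderate} if its height is at most $q^JJ^{O(1)}$. The same words apply to vectors of polynomials of degree $J^{O(1)}$ with such coefficients. Both classes of numbers are closed under inversion, and under polynomial expressions over $\FF_q$ of degree $J^{O(1)}$ in $J^{O(1)}$ arguments. In particular, they are preserved by Cramer's rule for systems of size $J^{O(1)}$. Twisting a light quantity at most $J+O(1)$ times gives a moderate one. By Lemma~\ref{L:approx}(c),
\begin{equation}\label{E:liouville}
q^{-U}\leq|y|\leq q^U\quad\text{for every moderate }y\neq0.
\end{equation}

For $P\in L'(t)[X]$ put $\tau P:=P^{(1)}(\Phi'^{-1}X)$, so that $(\tau P)(\psi')=P(\psi')^{(1)}$. Let $\mathfrak{I}\subset L'(t)[X]$ be the homogeneous ideal generated by all $\tau^jP$ with $j\geq0$, where $P\in L'[t][X]$ runs through the forms of degree $N$ or $2N$ with $\deg_tP\leq J^2$ and $P(\psi')=0$. It is $\tau$-stable and vanishes at $\psi'$. Boundedly many $j$ suffice, since the span of $P,\tau P,\dots$ stabilizes. Let $\bar\ell_{N'}$ be the codimension of $\mathfrak{I}$ in degree $N'$. Then
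\begin{equation}\label{E:doubling}
1\leq\bar\ell_N,\qquad\bar\ell_{2N}\leq3^r\bar\ell_N.
\end{equation}
To see the second inequality, count standard monomials for a monomial order. Halving the exponents of a standard monomial of degree $2N$, with suitable rounding, gives a standard monomial of degree $N$, and each of these arises at most $3^r$ times.

Fix $N'\in\{N,2N\}$ and write $\bar\ell:=\bar\ell_{N'}$. Let $f$ be the column of all $\ell$ monomials of degree $N'$ in $\psi'$, so that $f=Sf^{(1)}$. Identify the part of $\mathfrak{I}$ of degree $N'$ with a space $\cN$ of row vectors. Stability under $\tau$ means that $\cN S=\cN^{(1)}$, the span of the twists of the vectors of $\cN$.

Let $\Pi$ be a Pl\"ucker vector of $\cN$ with coprime entries in $L'[t]$. It has degree $O(J^2)$, and $\Pi\cdot\wedge S=\lambda\Pi^{(1)}$ for some nonzero $\lambda\in L'[t]$, where $\wedge S$ is the appropriate exterior power. Let $h(\Pi)$ be the projective height of its coefficients. Gauss's lemma at each absolute value gives $qh(\Pi)\leq h(\Pi)+O(1)$. Thus $\Pi$ is light once we scale one of its coefficients to $1$.

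Some entry $\Pi_0$ of $\Pi$ does not vanish at $\xi$. It singles out $\bar\ell$ \textit{basic} monomials, which form a basis modulo $\cN$. Let $\bar f$ be the corresponding part of $f$. We obtain an $\ell\times\bar\ell$ matrix $W$, whose basic rows form the identity matrix, such that $\Pi_0W$ is a light polynomial matrix and
\[
\cN=\{F\mid FW=0\},\qquad f=W\bar f.
\]
Put $V_{N'}:=(L'[t]/(t-\xi)^n)^{\bar\ell}$. We call $\rho\in V_{N'}$ a \textit{near-relation} if it is light and the first $n$ Taylor coefficients of $\rho\bar f$ at $\xi$ have absolute value at most $q^{-8U}$.

\smallskip
\textit{Step 3: for large $J$, at most $C_1N\bar\ell$ near-relations are linearly independent over $L'$.}
Suppose that $\rho_1,\dots,\rho_u$ are independent near-relations with $u>C_1N\bar\ell$. Put $T:=(n-C_1N)J$. For $0\leq j<J$, put $\xi_j:=\xi^{q^j}$ and $S_j:=S^{(j)}\cdots S^{(J-1)}$. Then $f^{(j)}=S_jf^{(J)}$, and $S_j$ is invertible at $\xi_j$ by our assumption on $\det\Phi$.

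We look for a row $F\in L'[t]^\ell$ of degree at most $T$, supported on the basic monomials, and for scalars $c_{jl}\in L'$, such that
\[
FS_j^{-1}W^{(j)}\equiv\sum_{l=1}^uc_{jl}\rho_l^{(j)}\pmod{(t-\xi_j)^n},\qquad0\leq j<J.
\]
These are $Jn\bar\ell$ linear equations with moderate coefficients in $(T+1)\bar\ell+Ju>Jn\bar\ell$ unknowns. So there is a nonzero moderate solution, and $F\neq0$ because the $\rho_l$ are independent. Consider
\[
\mathsf{E}:=Ff^{(J)}=FS_j^{-1}W^{(j)}\bar f^{(j)}.
\]
By \eqref{E:liouville}, its first $n$ Taylor coefficients at each $\xi_j$ have absolute value at most $q^{-7U}$.

We first check that $\mathsf{E}\neq0$. Otherwise $\det(S_0)FS_0^{-1}$ is a relation for $f$ of degree $O(J)\leq J^2$, so it lies in $\cN$. Then $F\in\cN S_0=\cN^{(J)}$, that is, $FW^{(J)}=0$. This contradicts the choice of the support of $F$.

Next we bound $\|\mathsf{E}\|$ from below. The $\ell+1$ series $\mathsf{E},\mathsf{E}^{(1)},\dots,\mathsf{E}^{(\ell)}$ are combinations of the $\ell$ entries of $f^{(J+\ell)}$ with moderate polynomial coefficients. Hence $\sum_lA_l\mathsf{E}^{(l)}=0$ for some moderate polynomials $A_l$, not all zero. Two nonzero terms must have the same Gauss norm, and $\|\mathsf{E}^{(l)}\|=\|\mathsf{E}\|^{q^l}$. So \eqref{E:liouville} gives
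\begin{equation}\label{E:lower}
\|\mathsf{E}\|\geq q^{-2U}.
\end{equation}

For the upper bound, write $\mathsf{E}=\mathsf{E}_0+\mathsf{E}_1$, where $\mathsf{E}_0$ consists of the terms of degree less than $nJ$. The disc $|t|\leq R:=q^{q^J}$ contains all the $\xi_j$. On this disc,
\[
|\mathsf{E}_1|\leq q^U\sup_{l\geq C_1NJ}\bigl(q^{l+T}|f_l|\bigr)^{q^J}\leq q^{-7U}.
\]
The last inequality follows from \eqref{E:decay}, because $C_1NJ/(N'\Delta)\geq(2B+1)J$ whereas $U\leq q^{2BJ}$. Therefore the first $n$ Taylor coefficients of $\mathsf{E}_0$ at each $\xi_j$ are also at most $q^{-7U}$. The $\xi_j$ have mutual distances at least $1$. So the divided differences of $\mathsf{E}_0$ at these points, each taken $n$ times, satisfy the same bound. Newton's interpolation formula gives $\|\mathsf{E}_0\|\leq R^{nJ}q^{-7U}\leq q^{-6U}$, as $U\geq q^{2J}$. Thus $\|\mathsf{E}\|\leq q^{-6U}$, contradicting \eqref{E:lower}.

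\smallskip
\textit{Step 4: conclusion.}
Fix $j$, and let $o:=\min(n,\ord_\xi P'_j(\psi'))$. Multiplication by $P'_j$ induces an $L'[t]$-linear map $\beta:V_N\to V_{2N}$ with a light matrix. By (1), \eqref{E:lip}, and Lemma~\ref{L:approx}(b), the first $n$ Taylor coefficients of $P'_j(\psi')$ at $\xi$ are $O(q^{-10U})$. So the image of $\beta$ is spanned by near-relations, and it has dimension at most $C_1N\bar\ell_{2N}$.

The kernel of $\beta$ has a light basis. If $\rho\in\ker\beta$, then $(t-\xi)^o\rho\bar f$ vanishes to order at least $n$ at $\xi$. Hence $(t-\xi)^o\ker\beta$ is spanned by near-relations, and $\dim\ker\beta\leq(o+C_1N)\bar\ell_N$. Since $\dim V_N=n\bar\ell_N$, we deduce from \eqref{E:doubling} that $o\geq n-C_2N$. This holds for every $j$, so $x'$ is a zero of $\fa_{i-1}$. By (3), $x'=x^*$ for large $J$.

Now $L'\subseteq\oK(x^*)$, so (2) gives $\bar\ell_N\geq\ell_N$. By (1) and Step~3, the submodule of $V_N$ generated by the images of the $P'_j$ has dimension at most $C_1N\bar\ell_N\leq n\bar\ell_N/2$. Let $c$ be the codimension in the statement; it is the same for the $P'_j$ as for the $P_j$. By Nakayama's lemma, the quotient of $V_N$ by this submodule is generated by $c$ elements, so it has dimension at most $nc$. Therefore $c\geq\bar\ell_N/2\geq\ell_N/2$.
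\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:spec}]
Let $Q=q^j$ be large, and put $\xi:=\theta^{1/Q}$ and $N:=\lfloor Q/(c_0C)\rfloor$. The entries of $\psi^{(j)}(\theta)$ are the $Q$-th powers of those of $\psi(\xi)$. Moreover,
\[
\psi(\theta)=\bigl(\Phi\Phi^{(1)}\cdots\Phi^{(j-1)}\bigr)(\theta)\,\psi^{(j)}(\theta),
\]
and the matrix here lies in $\GL_r(L)$. Hence the monomials of degree $N$ in $\psi(\xi)$ span over $L^{1/Q}$ a space of the same dimension as those in $\psi(\theta)$ span over $L$. This dimension is $O(N^\delta)$. We have $[L^{1/Q}:L]=Q^{e+1}$, so $[L^{1/Q}:L(\xi)]\leq c_0Q^e$ by Lemma~\ref{L:insep}. Thus the forms of degree $N$ over $L(\xi)$ which vanish at $\psi(\xi)$ make up a subspace of codimension $O(Q^eN^\delta)=O(N^{e+\delta})$.

Lift a basis of this subspace to forms $P_1,\dots,P_s$ over $L[t]$. By Lemma~\ref{L:insep}, the series $P_1(\psi),\dots,P_s(\psi)$ vanish at $\xi$ to order at least $Q/c_0\geq CN$. Proposition~\ref{P:zero} yields
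\[
\binom{N+g}{g}\leq\ell_N=O(N^{e+\delta}).
\]
Letting $Q$ tend to infinity, we obtain $g\leq e+\delta$.
\end{proof}

\section{The proof of the main result for products of isobaric \texorpdfstring{$t$}{t}-modules}\label{S:main}

We return to the notation of \S\ref{S:prelim} and first apply Theorem~\ref{T:spec} to generating functions.

\begin{proposition}\label{P:values}
Suppose that $|\theta|\neq1$, and that the abelian $t$-module $G$ and the point $\bal=\Exp_G(\by)$ are defined over an algebraically closed field $L$.
\begin{itemize}
\item[(i)] We have $\trdeg_KL(\bg(\theta))\geq\trdeg_{L(t)}L(t,\bu)$.
\item[(ii)] If $\rd\varphi(t)=\theta\Id_d$, then $R:=((t-\theta)\Theta^{-1})|_{t=\theta}$ and $\rd\bmm$ have rank $d$, and
\[
R\bigl(\bg(\theta)-\bb(\theta)\bigr)=-\rd\bmm\,\by.
\]
\end{itemize}
\end{proposition}

\begin{proof}
Iterating \eqref{E:diff} gives $\bu^{(j)}=\Theta_j\bu+\bb_j$ with $\bb_j\in L[t]^r$. Hence $L(t,\bg)=L(t,\bu)$, and
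\[
\bg=(\Theta_j^{(1)})^{-1}\bigl(\bg^{(j)}-\bb_j^{(1)}\bigr).
\]
If $|\theta|>1$, we take $j=1$ and apply Theorem~\ref{T:spec} to $(1,\bg)$.

If $|\theta|<1$, we use Lemma~\ref{L:slopes} to choose $j$ such that $\Theta_j^{-1}$ is regular at $t=\infty$, and we put $s:=1/t$. For large $l$, the vector $\psi:=(1,s^l\bg)$ is holomorphic on $|s|\leq|1/\theta|$ and satisfies $\psi=\Phi\psi^{(j)}$ with $\Phi$ regular at $s=0$. The finite poles of $\Phi$ are among the points $s=\theta^{-q^i}$ with $1\leq i\leq j$, and $\det\Phi$ vanishes only at $s=0$. Theorem~\ref{T:spec} applies with $q^j$, $s$, $1/\theta$ in place of $q$, $t$, $\theta$. This proves (i).

In (ii), the Smith form of $\Theta$ has $d$ entries equal to $t-\theta$ and all others equal to $1$, so $R$ has rank $d$. The entries of $\bmm$ span $\cM/\tau\cM$ over $\CC_v$, so $\rd\bmm$ has rank $d$. The identity follows by taking residues at $\theta$ in $\bu=\Theta^{-1}(\bg-\bb)$.
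\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:1}]
We may replace $L$ by the algebraic closure of $L(\bal)$. Let $E'_i$ be the $t$-module obtained by raising all coefficients of $\varphi_i(t^{Q_i})$ to the power $1/Q_i$. Since $Q_i\geq d_i$, the variable $t$ acts on $\Lie(E'_i)$ by the scalar $\theta$. By Lemma~\ref{L:restrict}, $E'_i$ is isobaric of weight $w_i/Q_i$. Raising coordinates to the power $Q_i$ is a bijective homomorphism $E'_i\to E_i$. It is compatible with the exponentials, and it carries the action of $a\in\bA$ to that of $a^{Q_i}$. It changes neither transcendence degrees nor dimensions.

We may thus assume that $\rd\varphi(t)=\theta\Id_d$, that the weights $w_i$ have the same $p$-adic valuation, and that $\mu(\bal)=\dim H$, where $H:=H_{\bal}$. Two choices of the $Q_i$ differ by a common power of $p$, so Lemma~\ref{L:orbits}(i) also shows that $\mu$ is well defined. If $v$ is finite, given by an irreducible polynomial $T(\theta)$, we replace $G$ by $G_T$. By Lemmas~\ref{L:restrict} and \ref{L:orbits}(i) our assumptions persist, and now $|\theta|\neq1$.

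Choose a basis over $L$ adapted to $\bal$. Let $r''$ be the rank of $H$, and put $L':=L(\bg'(\theta))$. By Proposition~\ref{P:values}(i) and Theorem~\ref{T:functional},
\[
\trdeg_KL(\bg(\theta))\geq\trdeg_{L(t)}L(t,\bg')+r''\geq\trdeg_LL'+r''.
\]
Here we used that $L(t,\bg')=L(t,\bu')$, and that evaluation at $\theta$ cannot raise a transcendence degree. It follows that
\[
\trdeg_KL+\trdeg_{L'}L'(\bg''(\theta))\geq r''.
\]
The matrix $R$ of Proposition~\ref{P:values}(ii) is block lower triangular. Its last diagonal block is the corresponding matrix for $H$, which has rank $\dim H$. So $\bg''(\theta)$ has transcendence degree at most $r''-\dim H$ over $L'(\by)$. We conclude that
\begin{equation}\label{E:main}
\trdeg_KL+\trdeg_{L'}L'(\by)\geq\dim H.
\end{equation}
As $L\subseteq L'$, this gives $\trdeg_KL(\by)\geq\mu(\bal)$.

Now let $L=\oK$, and choose $a\neq0$ with $\varphi(a)\bal\in H$. Suppose that $v$ is finite. For large $j$, the point $\Exp_G(\theta^ja(\theta)\by)$ of $H$ is close to the origin. Both $\Exp_G$ and $\Exp_H$ are local isomorphisms, so $\by\in\Lie(H)$. This space is defined over $\oK$, and (i) follows.

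Suppose that $v=\infty$ and that $G$ is uniformizable. Let $\bla_1,\dots,\bla_r$ be a basis of $\Lambda_G$. Apply \eqref{E:main} to the $t$-module $G^{r+1}$ and the vector $(\bla_1,\dots,\bla_r,\by)$. The relevant subgroup is $0\times H$, and by Proposition~\ref{P:values}(ii) the corresponding field $L'$ contains $\oK(\Lambda_G)$. This gives the inequality $\geq$ in (ii). For the converse, recall that the period lattice of an abelian $t$-module has rank at most the rank of the module, with equality exactly in the uniformizable case \cite[Lem.~2.4.1, Thm.~4]{And86}. Applying this to $H$ and $G/H$ shows that $H$ is uniformizable. Hence $a(\theta)\by\in\Lie(H)+\Lambda_G$, which gives the inequality $\leq$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:1}]
Take $G=E^m$, with all $Q_i$ equal to one power $Q\geq d$ of $p$. By Lemmas~\ref{L:restrict} and \ref{L:orbits}(iii), the difference module of $E_{t^Q}$ is semisimple and $\End(E_{t^Q})=\End(E)$. So Lemma~\ref{L:orbits}(ii) gives $\mu(\bal_1,\dots,\bal_m)=dm$, and Theorem~\ref{T:1} applies.
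\end{proof}

\begin{example}\label{Ex:mixed}
Let $p>2$, let $v$ be the place $\theta$, and let $\beta\in\oK^\times$ be $v$-adically small. The formula
\[
\varphi(t)(x_1,x_2,x_3):=(\theta x_1+x_1^q,\ \theta x_2+x_3,\ \theta x_3+x_2^q-2\beta x_1^q)
\]
defines an abelian extension $G$ of $\mathbf{C}$ by $\mathbf{C}^{\otimes2}$. Its weights $1$ and $2$ have the same $p$-adic valuation. Let $\by=(y_1,y_2,y_3)$ be the logarithm of $\bal:=(\beta,0,-\beta^2)$, and let $u$ be the first entry of $\cG_{\by}$, so that $u^{(1)}=(t-\theta)u+\beta$. The vector $(u,u^2,(t-\theta)u^2)$ vanishes at $t=\infty$ and satisfies $\varphi(t)\cdot\cG=t\cG+\bal$. These properties characterize $\cG_{\by}$. Taking residues at $\theta$ gives $y_3=-y_1^2$, and $y_1$ is transcendental by Corollary~\ref{C:1}.

For any power $Q$ of $p$, let $H$ be the identity component of the Zariski closure of $\varphi(\FF_q[t^Q])\bal$. As in the proof of Theorem~\ref{T:1}(i), $\by$ lies in the linear space $\Lie(H)$, which is defined over $\oK$. The quadratic relation prevents $\by$ from being a generic point of that space. Hence $\trdeg_KK(\by,\bal)<\dim H$.
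\end{example}

\section{The proof of the main result for \texorpdfstring{$G_n$ and $\cE_n$}{Gn and En}}\label{S:families}

In this section $v=\infty$, and $\phi$ and $G$ are as in Theorem~\ref{T:2}. Let $\Theta_\phi$ be the matrix of $\tau$ on the basis $1,\tau,\dots,\tau^{r-1}$ of the $t$-motive of $\phi$. Reading off the rows of the defining matrices in \cite[\S3, \S4]{GN24}, one finds a basis of the $t$-motive of $G$ for which
\begin{equation}\label{E:theta}
\Theta=(t-\theta)^n\Theta_\phi\ \text{ if }G=G_n,\qquad
\Theta=(t-\theta)^n\det(\Theta_\phi)(\Theta_\phi^{-1})^{\tr}\ \text{ if }G=\cE_n.
\end{equation}
For $n\geq1$ it consists of the first $r$ coordinate functions, taken in reverse order for $\cE_n$.

The Drinfeld module $\phi$ is simple, because nonzero left ideals of $\CC_\infty[\tau]$ have finite codimension. Dualizing and twisting by a module of rank one preserve simplicity. Hence $G$ is simple, and $K_G$ is isomorphic to the fraction field of $\End(\phi)$. Its degree $s$ over $\FF_q(t)$ divides $r$. Both $(t-\theta)^n$ and $(t-\theta)^{n+1}$ occur in the Smith form of $\Theta$, so $\rd\varphi(t)$ has a Jordan block of size prime to $p$.

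Let $Q$ be a power of $p$. We write $\bu^{[Q]}_{\by}$ for the vector of the $Qr$ series in $t^Q$ obtained by expanding $\bu_{\by}$ in the basis $1,t,\dots,t^{Q-1}$. The expansion $\cG_{\by}=\sum_i\Exp_G(\rd\varphi(t)^{-i-1}\by)t^i$ shows that $\bu_{\by}^{[Q]}$ is the vector $\bu$ of the $t$-module $G_{t^Q}$, for the basis formed by the $t^{Q-1-j}m_i$ with $0\leq j<Q$.

\begin{proposition}\label{P:periods}
Let $\bla_1,\dots,\bla_k\in\Lambda_G$ be linearly independent over $K_G$. Suppose that $Q=1$, or $p\nmid d$, or $k<r/s$. Then the $Qrk$ entries of $\bu^{[Q]}_{\bla_1},\dots,\bu^{[Q]}_{\bla_k}$ are algebraically independent over $\CC_\infty(t^Q)$.
\end{proposition}

\begin{proof}
Let $\Upsilon$ be the matrix whose columns are the vectors $\bu$ of $\phi$ at a basis of $\Lambda_\phi$. It is invertible and satisfies $\Upsilon^{(1)}=\Theta_\phi\Upsilon$ (see \cite[\S3.4]{CP12}). Put $(\Upsilon_0,\nu):=(\Upsilon,n)$ for $G_n$, and $(\Upsilon_0,\nu):=((\Upsilon^{-1})^{\tr},-n-1)$ for $\cE_n$. In both cases $1+r\nu=\pm d$. Write $\chi(X):=\det(X)^\nu X$.

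By \eqref{E:theta}, a constant multiple $\Upsilon_G$ of $\chi(\Upsilon_0)$ satisfies $\Upsilon_G^{(1)}=\Theta\Upsilon_G$. Hence $\bu_{\bla_i}=\Upsilon_Gc_i$ with $c_i\in\FF_q(t)^r$. Conjugation by $\Upsilon_0$ embeds $K_G$ in $\Mat_r(\FF_q(t))$. The map $\bla\mapsto\bu_{\bla}$ on $\Lambda_G$ is injective and compatible with endomorphisms, so the $c_i$ are linearly independent over $K_G$. Let $F:=\FF_q((t))$, and let $\cC$ be the centralizer of $K_G$ in $\Mat_r(F)$. The linear map
\[
\pi:\cC\to(F^r)^k,\qquad X\mapsto(Xc_1,\dots,Xc_k),
\]
is then surjective.

Consider a polynomial relation among the entries of the $\bu_{\bla_i}^{[Q]}$. Let $L_0$ be a finitely generated field over which this relation, $\phi$, its endomorphisms, and the constant above are defined. The Galois group of $L_0^{\mathrm{sep}}/L_0$ acts on the coefficients of $\Upsilon$, multiplying $\Upsilon$ on the right by the $t$-adic representation of $\phi$ (see \cite[\S3.2]{CP12}). By Pink's theorem \cite[Thm.~0.2]{Pink97}, which holds over finitely generated fields of generic characteristic, the image of this representation is open in the centralizer of $\End(\phi)$. So there is an open subgroup $\mathcal{U}\subset\cC^\times$ such that the relation remains true when $(c_1,\dots,c_k)$ is replaced by any point of $\pi(\chi(\mathcal{U}))$. As $\Upsilon_G$ is invertible, it suffices to show that this set is Zariski dense in $(F^r)^k$, regarded as a vector space over $\FF_q((t^Q))$.

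For scalars $z$ we have $\chi(zX)=z^{\pm d}\chi(X)$. So $\chi$ is dominant on $\cC$, and this settles the case $Q=1$. In the other cases we show that $\pi(\chi(\mathcal{U}))$ contains a nonempty open set. It is enough to check that the differential at the identity,
\[
X\longmapsto\pi(X+\nu\Tr(X)\Id_r),
\]
is surjective. If $p\nmid d$, the map $X\mapsto X+\nu\Tr(X)\Id_r$ is bijective. If $p\mid d$, then $p\nmid r$, so $p\nmid s$. When $k<r/s$, there is a $K_G$-linear projector of rank one which kills all the $c_i$, and its trace is $s\neq0$. Hence $\pi$ is already surjective on the elements of trace zero, and on these the differential equals $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:2}]
Take $Q=1$ for (i), and take a power $Q\geq d$ of $p$ for (ii). Let $Y$ be the $K_G$-span of the $\by_\ell$. Inside their $\End(G)$-span, choose periods $\bla_1,\dots,\bla_k$ forming a basis of $Y\cap K_G\Lambda_G$, and complete them by $\bz_1,\dots,\bz_{m-k}$ to a basis of $Y$. Outside the excluded case, the hypothesis of Proposition~\ref{P:periods} holds.

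The points $\Exp_G(\bz_j)$ are linearly independent over $\End(G)$. By Lemmas~\ref{L:restrict} and \ref{L:orbits}, the $\FF_q[t^Q]$-orbit of the exponential of $(\bla_1,\dots,\bla_k,\bz_1,\dots,\bz_{m-k})$ is therefore dense in $0\times G^{m-k}$. Theorem~\ref{T:functional} for $G_{t^Q}^m$, together with Proposition~\ref{P:periods}, shows that the $Qrm$ entries of the $\bu^{[Q]}_{\bla_i}$ and $\bu^{[Q]}_{\bz_j}$ are algebraically independent over $\CC_\infty(t^Q)$. Since $\cG_{\rd e\,\by}=e\cdot\cG_{\by}$ for $e\in\End(G)$, they are affine-linear over this field in the $Qrm$ entries of the $\bu^{[Q]}_{\by_\ell}$. The latter are thus algebraically independent as well.

Apply Proposition~\ref{P:values} to $G_{t^Q}^m$ and $(\by_1,\dots,\by_m)$ over $\overline{L_1}$. By its first part, the $Qrm$ corresponding values generate over $\overline{L_1}$ a field of transcendence degree at least $Qrm$ over $K$. If $Q\geq d$, its second part shows that these values have transcendence degree at most $Qrm-dm$ over $\overline{L_1}(\by_1,\dots,\by_m)$. This proves (ii).

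If $Q=1$, the entries of $\bg_{\by_\ell}(\theta)$ are the quasi-logarithms of $\by_\ell$ for the biderivations $t\mapsto\tau m_i$, by \cite[Prop.~4.3.5]{NP21}. These biderivations represent a basis of the de Rham module. A change of basis or of representatives alters the quasi-logarithms by an invertible affine map over $\overline{L_1}$. Finally, let $n\geq1$. The last $r$ rows of $\varphi(t)$ show that the $\tau m_i$ span the same $\overline{L}$-vector space as the elements $(t-\theta)\varepsilon$ of $\cM$, where $\varepsilon$ runs through the last $r$ coordinate functions. The value of $((t-\theta)\varepsilon)\cdot\cG_{\by}$ at $\theta$ is $\varepsilon(\Exp_G(\by))-\varepsilon(\by)$. This proves (i).
\end{proof}

\begin{remark}\label{R:exception}
Let $n\geq2$ and $p\mid d$. Let $\phi$ be defined over $\oK$ with $\End(\phi)=\bA$, and let $\by_1,\dots,\by_r$ be a basis of $\Lambda_G$. Since $\det\chi(\Upsilon_0)=\det(\Upsilon_0)^{\pm d}$, the determinant of $(\bg_{\by_1},\dots,\bg_{\by_r})$ is a $p$-th power times an element of $\FF_q(t)$. Its logarithmic derivative at $\theta$ therefore lies in $K$. Sending $\by$ to the principal part of $\bu_{\by}$ at $\theta$ identifies $\Lie(G)$, over $\oK$, with $\Theta^{-1}\mathcal{O}^r/\mathcal{O}^r$, where $\mathcal{O}=\CC_\infty[[t-\theta]]$. As $(t-\theta)^2$ divides $\Theta$, the values at $\theta$ of $\bg_{\by_\ell}=\Theta\bu_{\by_\ell}$ and of its derivative are $2r$ independent $\oK$-linear forms in $\by_\ell$. So the $dr$ coordinates of $\by_1,\dots,\by_r$ are algebraically dependent, and the exception in Theorem~\ref{T:2}(ii) cannot be removed.
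\end{remark}

\end{document}
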